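# The sharp order of rarefaction of real algebraic hypersurfaces with large Betti numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a positive real Hermitian line bundle on an $n$-dimensional real projective manifold with real points. We show that the real zero locus of a Gaussian real section of $L^d$ has total Betti number at least $t$ with probability $\exp(-\Theta(t^{1+2/n}/d))$. This holds for all $t$ between a constant multiple of the mean and any fixed fraction, smaller than one, of the Smith–Thom bound. In particular, maximal hypersurfaces have probability at most $\exp(-cd^{n+1})$. The lower bound also shows that every such manifold contains asymptotically maximal hypersurfaces.

## 1. Introduction

Let $X$ be a smooth connected complex projective variety of dimension $n\ge1$, with a real structure such that $\mathbb RX\neq\emptyset$. Let $L$ be a real holomorphic line bundle with a smooth real Hermitian metric $h$ of positive curvature $\omega$. Put $v(L)=\int_Xc_1(L)^n$.

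The $L^2$ product defined by $h^d$ and $\omega^n/n!$ induces a Gaussian probability $\mathbb P$ on the space $\mathbb RH^0(X,L^d)$ of real sections. We write $Z_s$ for the zero locus of $s$, $b_i$ for Betti numbers modulo 2, and $b_*=\sum b_i$. For smooth $Z_s$, the Smith–Thom inequality gives
$$b_*(\mathbb RZ_s)\le b_*(Z_s)=v(L)d^n+O(d^{n-1}).$$
The hypersurface is *maximal* if the inequality is an equality. The mean of $b_*(\mathbb RZ_s)$ has order $d^{n/2}$ [GW2, GW3].

### Previous results

- Gayet and Welschinger [GW1] proved that for $n=2$, curves within $O(d)$ of being maximal have probability $O(e^{-cd})$. For $n=1$ they bounded the probability of at least $t$ real zeros by $Cd^{3/2}e^{-ct^2/d}$.
- For Kostlan polynomials, Diatta and Lerario [DL] proved $\mathbb P(b_*\ge ad^n)=O(e^{-cd})$ for every $a>0$. For a general threshold $t$, their approximation theorem gives a bound of the form $d^C\exp(-ct^{2/n}/d)$.
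- For general $(X,L,h)$, Ancona [An1] proved $\mathbb P(b_*\ge ad^n)=O(d^{-\infty})$ for $a$ sufficiently close to $v(L)$. For hypersurfaces within $O(d^{n-1})$ of being maximal he obtained $O(e^{-c\sqrt d\log d})$, and $O(e^{-cd})$ if $h$ is analytic.

There are extensions to complete intersections [An2] and to sub-Gaussian coefficients [BKa]. For $n\geq2$ I know of no earlier bound smaller than $e^{-cd}$, even for Kostlan plane curves.

For polynomials in one variable, large deviations of the zeros at speed $d^2$ are known [ZZ, Bu], and concentration of the number of real roots is studied in [ANW]. The speed $d^{n+1}$ is known for the volume of complex zero sets [SZZ].

### New results

**Theorem 1.** There are constants $c,C>0$, depending only on $(X,L,h)$, with the following properties.

**(a)** For all large $d$ and all $t\ge Cd^{n/2}$,
$$\mathbb P\big(b_*(\mathbb RZ_s)\ge t\big)\le\exp\big(-c\,t^{1+2/n}/d\big).$$

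**(b)** For all large $d$ and all $d^{n/2}\le t\le cd^n$,
$$\mathbb P\big(b_i(\mathbb RZ_s)\ge t\text{ for all }0\le i\le n-1\big)\ge\exp\big(-C\,t^{1+2/n}/d\big).$$

**(c)** For every $0<a<v(L)$ there is $C_a$ such that, for all large $d$ and all $d^{n/2}\le t\le ad^n$,
$$\mathbb P\big(b_*(\mathbb RZ_s)\ge t\big)\ge\exp\big(-C_a\,t^{1+2/n}/d\big).$$

Taking $t=ad^n$ gives the optimal form of [An1, Theorem 1.1] and strengthens [An1, Theorem 1.2].

**Corollary 2.** For every $0<a<v(L)$ there are $c_a,C_a>0$ such that, for large $d$,
$$e^{-C_ad^{n+1}}\le\mathbb P\big(b_*(\mathbb RZ_s)\ge ad^n\big)\le e^{-c_ad^{n+1}}.$$
In particular, hypersurfaces that are maximal, or within $O(d^{n-1})$ of being maximal, have probability at most $e^{-cd^{n+1}}$.

No analyticity of $h$ is needed. We claim no lower bound for exactly maximal hypersurfaces, which need not exist.

Since $Z_s$ is almost surely smooth, letting $a\to v(L)$ in (c) gives a deterministic consequence.

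**Corollary 3.** For large $d$ there are smooth real hypersurfaces $Z_d\in|L^d|$ with $b_*(\mathbb RZ_d)/b_*(Z_d)\to1$.

This was known for projective spaces [IV], toric varieties [Be] and surfaces [GW1]. The general case is stated as open in [An3]. Our proof uses the result of [IV].

### Method

The arguments of [DL, An1] show that a section with rich topology is close to the discriminant, so that it has one nearly singular point. We show that it has about $t$ nearly degenerate critical points, and that a fixed proportion of them impose quantitatively independent conditions. This gains a factor $t$ in the exponent.

The key step is Lemma 6. It takes a high root of a section by using the section as a plurisubharmonic weight. This device comes from the Bombieri–Skoda method [Sk] and Demailly's approximation theorem [De2].

The lower bounds build on the barrier method [NS, GW2]. They use Chebyshev polynomials, as do Chmutov's hypersurfaces and the barriers of [BKi]. Part (c) combines degeneration to the Okounkov body (compare [And]) with the idea of Viro's patchworking.

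## 2. Conventions and standard tools

Throughout, $d$ is large. The letters $c,C$ denote positive constants that may change from line to line. In Sections 2 and 3 they depend only on $(X,L,h)$. Later they may also depend on choices that are fixed before $d$.

Normalize $\omega=i\partial\bar\partial\varphi$, where $e^{-\varphi}$ is the squared norm of a local holomorphic frame of $L$. Put
$$A=L^d,\qquad\omega_d=d\,\omega .$$
**All distances $\rho(x,y)$, balls, volumes and $L^2$ norms $\|\cdot\|$ refer to $\omega_d$.** This rescaling does not change the probabilities in Theorem 1, because the events are cones. So we take $s=\sum\xi_is_i$, where $(s_i)$ is a real orthonormal basis of $H^0(X,A)$ and the $\xi_i$ are independent standard real Gaussians. Put
$$V=\operatorname{vol}(\mathbb RX)\asymp d^{n/2}.$$

Fix a smooth radial function $\chi:\mathbb C^n\to[0,1]$, supported in $|z|<1$ and equal to $1$ on $|z|\le1/2$. The *real part* of a section is its average with its conjugate under the real structure.

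The following standard facts hold uniformly in $d$.

**(G1) Charts.** Every $x\in X$ is the centre of a holomorphic chart $\{|z|<c\sqrt d\}$ in which $\omega_d$ is uniformly comparable to the Euclidean metric and $\rho(x,\cdot)\asymp|z|$. On it, $A$ has a holomorphic frame $e_x$ with
$$|e_x|^2=e^{-\varphi_x},\qquad c|z|^2\le\varphi_x\le C|z|^2 .$$
For real $x$, the chart and frame are real. To obtain them, remove the pluriharmonic part of the 2-jet of $\varphi$ at $x$ and dilate by $\sqrt d$.

**(G2) Volumes.** We have $\operatorname{vol}B(x,r)\le Cr^{2n}$ and $\operatorname{vol}(\mathbb RX\cap B(x,r))\le Cr^n$. For $r\le\sqrt d$ the reverse bounds hold with another constant, provided $x$ is real in the second one. In particular, for $\beta>0$, the sum of $e^{-\beta\rho(x,\cdot)}$ over any 1-separated set is at most $C_\beta$.

**(G3) Pointwise bounds.** A holomorphic section $P$ of $A^q$ on $B(x,1)$ satisfies $|P(x)|^2\le C_q\int_{B(x,1)}|P|^2$. The Bergman kernel asymptotics [Ze] give $c\le\sum|s_i|^2\le C$ on $X$.

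**(G4) Smoothing.** For every 1-Lipschitz function $\phi$ on $X$ there is a smooth $\tilde\phi$ with $|\tilde\phi-\phi|\le C$ and $-C\omega_d\le i\partial\bar\partial\tilde\phi\le C\omega_d$. To obtain it, interpolate the values of $\phi$ on a unit net by a partition of unity.

We also use two $L^2$ theorems.

**(H) Hörmander–Demailly** [De1]. Let $q\ge1$ be an integer, and let $\psi$ be quasi-plurisubharmonic with $i\partial\bar\partial\psi\ge-(q-\frac12)\omega_d$. Let $\zeta$ be a smooth section of $A^q$ with $\int|\bar\partial\zeta|^2e^{-\psi}<\infty$. Then there is $P\in H^0(X,A^q)$, depending linearly on $\zeta$, with
$$\int_X|P-\zeta|^2e^{-\psi}\le C\int_X|\bar\partial\zeta|^2e^{-\psi}.$$
Indeed, $A^q\otimes K_X^{-1}$ with the weight $\psi$ has curvature at least $\omega_d/4$ for large $d$. Linearity comes from taking the minimal solution.

**(OT) Ohsawa–Takegoshi** [OT]. If $\Phi$ is plurisubharmonic on $\{|z|<R\}\subset\mathbb C^n$ and $\Phi(0)=0$, there is a holomorphic function $G$ on this ball with $G(0)=1$ and $\int|G|^2e^{-\Phi}\le C(n,R)$.

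## 3. The upper bound

### 3.1 Critical points

Let $\tau=\sum s_i^2\in H^0(X,A^2)$. By (G3), $|\tau|\le C$ on $X$ and $|\tau|\ge c$ on $\mathbb RX$. In a local frame $\mathbf e$, write $s=f\mathbf e$ and $\tau=g\mathbf e^2$, and set
$$F=F_s=\big(g\,\partial f-\tfrac12f\,\partial g\big)\otimes\mathbf e^3 .$$
This does not depend on the frame. It is a holomorphic section of $T^*X\otimes A^3$, linear in $s$. Over $\mathbb RX$ it is a section of a real Euclidean bundle $\mathcal E$ of rank $n$.

Let $N(s)$ be the number of real zeros of $F$. At such a zero $x$, let $J(x)$ be the absolute value of the determinant of the derivative $T_x\mathbb RX\to\mathcal E_x$.

Since $A$ is very ample, the maps $s\mapsto s(x)$ and $s\mapsto F_s(x)$ are onto the real fibres at every real $x$. By Sard's theorem, almost surely $s$ and $F$ both vanish transversally on $\mathbb RX$.

In that case $-\log(s^2/\tau)$ is a proper Morse function on $\mathbb RX\setminus\mathbb RZ_s$. It is bounded below, and its critical points are zeros of $F$. The Thom isomorphism and the Morse inequalities give
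$$b_*(\mathbb RZ_s)=b_*(\mathbb RX,\mathbb RX\setminus\mathbb RZ_s)\le b_*(\mathbb RX)+N(s).\tag{1}$$

We measure the local size of $s$ by
$$w(x)=\sup_{y\in X}\big(\log^+|s(y)|-\rho(x,y)\big).$$
This function is nonnegative and 1-Lipschitz. In the chart and frame at $x$, Cauchy's estimates give
$$\|F\|_{C^2(|z|\le1)}\le Ce^{w(x)}.\tag{2}$$
For real $k\ge1$ define
$$S_k=\{x\in\mathbb RX:\ F(x)=0,\ \ w(x)\le k,\ \ J(x)\ge e^{-k}\}.$$
These sets increase with $k$. Almost surely they exhaust the real zeros of $F$.

### 3.2 Three deterministic lemmas

In this subsection $s$ is any real section. The constants do not depend on $s$, $k$ or $d$.

**Lemma 4 (interpolation).** There is a constant integer $q$ with the following property. For every $k\ge1$ the set $S_k$ is finite, and there is a linear map $E:\bigoplus_{x\in S_k}A^q_x\to H^0(X,A^q)$ with
$$(Ea)(x)=a_x\quad(x\in S_k),\qquad\|Ea\|^2\le e^{Ck}\sum_x|a_x|^2 .$$

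*Proof.* Assume $S_k\ne\emptyset$, and let $x\in S_k$. By (2) and $J(x)\ge e^{-k}$, the least singular value of the derivative of $F$ at $x$ is at least $ce^{-nk}$. Taylor's formula and (2) give, in the chart at $x$,
$$|F(z)|\ge ce^{-nk}|z|\qquad\text{for }|z|\le ce^{-(n+1)k}.\tag{3}$$
So the points of $S_k$ are $ce^{-(n+1)k}$-separated. Take $r=c'e^{-(n+1)k}$ with a constant $c'$ so small that the coordinate balls $\{|z|\le r\}$ about these points are disjoint and (3) holds on them.

Identify $a_x$ with a number by means of $e_x^q$, and put
$$\zeta=\sum_{x\in S_k}\chi(z/r)\,a_xe_x^q,\qquad\psi=n\log|F|^2-2n\tilde w .$$
By (2), $\psi\le C$. The curvature of $T^*X\otimes A^3$ is bounded with respect to $\omega_d$, so $i\partial\bar\partial\log|F|^2\ge-C\omega_d$. With (G4), this gives $i\partial\bar\partial\psi\ge-C\omega_d$. Hence (H) applies for a sufficiently large constant $q$.

On the annuli $r/2\le|z|\le r$ we have $e^{-\psi}\le e^{Ck}$, by (3) and $w(x)\le k$. Therefore
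$$\int|\bar\partial\zeta|^2e^{-\psi}\le e^{Ck}\sum|a_x|^2 .$$
Let $Ea$ be the section given by (H). The norm bound follows from $\psi\le C$.

Near $x\in S_k$, the section $Ea-\zeta$ is holomorphic, while $e^{-\psi}$ is comparable to the non-integrable function $|z|^{-2n}$. So $Ea-\zeta$ vanishes at $x$. ∎

We will use twice that vanishing to order at least $m$ at a point imposes at most $m^n$ linear conditions.

**Lemma 5 (local count).** There is $c_0>0$ such that every ball of radius $R$, with $1\le R\le\min(\sqrt k,c_0\sqrt d)$, contains at most $Ck^n$ points of $S_k$.

*Proof.* Let $p$ be the centre. In the chart at $p$, the ball lies in $\{|z|\le R'\}$ with $R'=CR$. For small $c_0$, the chart contains $\{|z|\le2R'\}$.

Suppose the ball contains a set $S$ of $m^n+1$ points of $S_k$. Then there is a unit vector $a$ supported on $S$ such that $P=Ea$ vanishes to order $m$ at $p$. By Lemma 4, (G1), (G3) and $R^2\le k$, we have $|P/e_p^q|\le e^{Ck}$ on $|z|\le2R'$.

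The Schwarz lemma gives $|P|\le2^{-m}e^{Ck}$ on $|z|\le R'$. Thus
$$1=\sum_{x\in S}|P(x)|^2\le(m^n+1)4^{-m}e^{Ck},$$
which forces $m\le Ck$. ∎

Covering by balls of radius $\sqrt k$, respectively $1$, and using (G2), we obtain
$$\#S_k\le CVk^{n/2}\qquad(1\le k\le c_0^2d),\tag{4}$$
$$\sum_{x\in S_k}e^{-\rho(x,y)}\le Ck^n\qquad(k\ge1,\ y\in X).\tag{5}$$

Put $I(s)=\int_{\mathbb RX}e^{2w}$. For real $x$ we have $e^{2w(x)}\le C\int_{\mathbb RX\cap B(x,1)}e^{2w}$. By Lemma 5, the unit balls about the points of $S_k$ overlap at most $Ck^n$ times. Hence
$$\#\{x\in S_k:w(x)>k/2\}\le Ck^ne^{-k}I(s)\qquad(k\ge1).\tag{6}$$

Lemma 4 interpolates in $A^q$ at a cost $e^{Ck}$. The next lemma replaces $A^q$ by $A$, and $C$ by a small constant, at the price of keeping only a fixed proportion of the points.

**Lemma 6 (selection).** There is a constant integer $Q$ with the following property. Let $k\ge1$ and $S'\subset S\subset S_k$, with $\#S>Q^n\#S'$. Then there is $x\in S\setminus S'$ such that, for every $\xi\in\mathcal E_x$, some $\sigma\in\mathbb RH^0(X,A)$ satisfies
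$$F_\sigma|_{S'}=0,\qquad F_\sigma(x)=\xi,\qquad\|\sigma\|^2\le Ce^{k/(2n)}|\xi|^2 .$$

*Proof. Step 1: choice of $x$.* By counting dimensions, there is a unit vector $a$ supported on $S$ such that $P=Ea$ vanishes to order $Q$ at every point of $S'$. By (5) and Lemma 4,
$$\sum_{x\in S}\int_X|P|^2e^{-\rho(x,\cdot)}\le Ck^n\|P\|^2\le e^{C_1k}=e^{C_1k}\sum_{x\in S}|P(x)|^2 ,$$
where **$C_1$ does not depend on $Q$**. So some $x\in S$ satisfies
$$\int_X|P|^2e^{-\rho(x,\cdot)}\le e^{C_1k}|P(x)|^2 .$$
The left side is positive, so $P(x)\ne0$ and $x\notin S'$. Rescale $P$ so that $|P(x)|=1$. By (G3),
$$|P(y)|^2\le Ce^{C_1k+\rho(x,y)}\qquad(y\in X).$$

*Step 2: a weight.* Let $\tilde\rho$ be a smoothing of $\rho(x,\cdot)$ as in (G4), normalized by $\tilde\rho(x)=0$. Put
$$u=\frac{n+1}Q\big(\log|P|^2-\tilde\rho\big).$$
Then $u\le Ck/Q$ and $i\partial\bar\partial u\ge-(C/Q)\omega_d$, with $C$ independent of $Q$. Fix $Q$ so large that
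$$u\le\frac k{2n},\qquad i\partial\bar\partial u\ge-\tfrac14\omega_d .$$
We also have $u(x)=0$. Near each $y\in S'$, the function $e^{-u}$ is at least a positive multiple of $\rho(y,\cdot)^{-2n-2}$. A holomorphic section that is square integrable against such a weight has zero 1-jet at $y$.

*Step 3: construction of $\sigma$.* In the chart at $x$, let
$$\lambda=(n+1)\chi(z/R)\log|z/R|^2,$$
extended by zero. Then $\lambda\le0$ and $i\partial\bar\partial\lambda\ge-CR^{-2}\omega_d$. Fix a constant $R$ for which $i\partial\bar\partial\lambda\ge-\frac14\omega_d$.

The function $u+\varphi_x$ is plurisubharmonic on $|z|<R$ and vanishes at $0$. By (OT) there is a holomorphic $G$ with
$$G(0)=1,\qquad\int_{|z|<R}|Ge_x|^2e^{-u}\le C .$$
Given a real linear form $l(z)$, put $\zeta=\chi(z/R)\,l\,G\,e_x$. Since $\lambda$ is bounded on the support of $\bar\partial\zeta$,
$$\int|\zeta|^2e^{-u}+\int|\bar\partial\zeta|^2e^{-u-\lambda}\le C|l|^2 .$$
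Apply (H) to the bundle $A$ and the weight $u+\lambda$. It gives $\sigma\in H^0(X,A)$ with
$$\int|\sigma-\zeta|^2e^{-u-\lambda}\le C|l|^2 .$$

The pole of $\lambda$ forces $\sigma$ to have the same 1-jet at $x$ as $le_x$. Since $\lambda\le0$, we also have $\int|\sigma|^2e^{-u}\le C|l|^2$. Thus $\sigma$ has zero 1-jet on $S'$, and $\|\sigma\|^2\le Ce^{k/(2n)}|l|^2$.

The points and jets involved are real, so replacing $\sigma$ by its real part preserves these properties. Finally, $F_\sigma|_{S'}=0$ and $F_\sigma(x)=g(0)\,\partial l\otimes e_x^3$ with $g(0)\asymp1$. Choose $l$ so that this equals $\xi$. ∎

### 3.3 Two probability estimates

Let $M_k=\#\{x\in S_k:J(x)<e^{-k/2}\}$.

**Lemma 7.** For all $k\ge1$ and all integers $m\ge1$,
$$\mathbb P\big(M_k>Q^n(m-1)\big)\le\frac{(CVe^{-k/4})^m}{m!}.$$

*Proof.* For a fixed tuple $\mathbf x\in(\mathbb RX)^m$, let $\Sigma(\mathbf x)$ be the covariance matrix, in orthonormal frames, of the Gaussian vector
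$$\mathbf F(\mathbf x)=(F(x_1),\dots,F(x_m)).$$
For a small constant $c_1>0$, define
$$\Omega=\{\mathbf x\in(\mathbb RX)^m:\det\Sigma(\mathbf x)>(c_1e^{-k/2})^m\}.$$
This set is open, deterministic and invariant under permutations. For $\mathbf x\in\Omega$, the density of $\mathbf F(\mathbf x)$ is at most $(Ce^{k/4})^m$.

Let $Y$ be the sum of $\prod_iJ(x_i)^{-1}$ over the nondegenerate zeros of $\mathbf F$ in $\Omega$. Let $B_r$ be the ball of radius $r$ in $\mathbb R^{nm}$. Changing variables near each such zero gives
$$Y\le\liminf_{r\to0}\frac{\operatorname{vol}\{\mathbf x\in\Omega:|\mathbf F(\mathbf x)|<r\}}{\operatorname{vol}B_r}.$$
By Fatou's lemma and Fubini's theorem, as in the Kac–Rice formula,
$$\mathbb EY\le(CVe^{k/4})^m.\tag{7}$$

Now fix a section with $M_k>Q^n(m-1)$, and let $S$ be the set counted by $M_k$. Apply Lemma 6 successively, with $S'=\{x_1,\dots,x_{i-1}\}$, to obtain distinct points $x_1,\dots,x_m\in S$. We claim that this tuple lies in $\Omega$.

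Let $H_i$ be the space of real sections $\sigma$ such that $F_\sigma$ vanishes at $x_1,\dots,x_{i-1}$. Let $\pi_i:H_i\to\mathcal E_{x_i}$ be the map $\sigma\mapsto F_\sigma(x_i)$. The successive Schur complements of $\Sigma(\mathbf x)$, that is, the conditional covariances, are the operators $\pi_i\pi_i^*$. Lemma 6 gives $\pi_i\pi_i^*\ge ce^{-k/(2n)}\mathrm{Id}$. Hence
$$\det\Sigma(\mathbf x)=\prod_i\det(\pi_i\pi_i^*)\ge(c^ne^{-k/2})^m .$$
This proves the claim if $c_1$ is small enough.

All $m!$ permutations of the tuple contribute to $Y$, so $Y\ge m!\,e^{km/2}$. The lemma follows from (7) and Markov's inequality. ∎

**Lemma 8.** There is $C$ such that $\mathbb P(I(s)>Cy)\le e^{-y}$ for all $y\ge V$.

*Proof.* By (G3), $e^{2w(x)}\le1+C\int_X|s|^2e^{-2\rho(x,\cdot)}$. Thus $I(s)\le V+C\mathcal Q(s)$, where
$$\mathcal Q(s)=\int_X|s|^2\kappa,\qquad\kappa=\int_{\mathbb RX}e^{-2\rho(x,\cdot)}\,dx .$$
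By (G2), $\kappa\le C$ and $\int_X\kappa\le CV$. So the eigenvalues $\lambda_i\ge0$ of the quadratic form $\mathcal Q$ are at most $C$. By (G3) their sum is at most $CV$. For small $c$,
$$\mathbb Ee^{c\mathcal Q}=\prod_i(1-2c\lambda_i)^{-1/2}\le e^{CV}.$$
Markov's inequality finishes the proof. ∎

### 3.4 Proof of Theorem 1(a)

Let $D_0\le D\le c_0^2d$, where $D_0$ is a large constant. For integers $i\ge1$ put
$$t_0=VD^{n/2},\qquad k_i=2^iD,\qquad m_i=\lceil2^{-i/2}t_0\rceil .$$
Almost surely, each real zero of $F$ outside $S_D$ lies in $S_{k_i}\setminus S_{k_i/2}$ for some $i\geq 1$. It then satisfies $J<e^{-k_i/2}$ or $w>k_i/2$. By (4) and (6),
$$N(s)\le Ct_0+\sum_{i\ge1}M_{k_i}+CI(s)\sum_{i\ge1}k_i^ne^{-k_i}\le Ct_0+\sum_{i\ge1}M_{k_i}+\frac{CI(s)}D.\tag{8}$$

We have $V/m_i\le2^{i/2}\le k_i$. For $D_0$ large, Lemma 7 and $m!\ge(m/e)^m$ give
$$\mathbb P\big(M_{k_i}>Q^n2^{-i/2}t_0\big)\le\big(Ck_ie^{-k_i/4}\big)^{m_i}\le e^{-k_im_i/8}\le\exp\big(-2^{i/2}Dt_0/8\big).$$
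Lemma 8 gives $\mathbb P(I(s)>CDt_0)\le e^{-Dt_0}$.

For large $d$ these probabilities sum to at most $e^{-Dt_0/8}$. Outside the corresponding events, (8) gives $N(s)\le Ct_0$. By (1), there is therefore a constant $C_2$ with
$$\mathbb P\big(b_*(\mathbb RZ_s)\ge C_2VD^{n/2}\big)\le\exp\big(-VD^{1+n/2}/8\big).\tag{9}$$

Given $t\ge C_2VD_0^{n/2}$, take $D=(t/(C_2V))^{2/n}$. If $D\le c_0^2d$, then (9) is the required bound, because $V^{2/n}\asymp d$.

Otherwise, (9) with $D=c_0^2d$ bounds the probability by $e^{-cd^{n+1}}$. This suffices when $t\le2v(L)d^n$. For larger $t$ the probability is zero, by the Smith–Thom inequality. ∎

## 4. Stable copies of a model hypersurface

Let $B=\{y\in\mathbb R^n:|y|\le1/2\}$. A *model* is a real polynomial $\Pi$ such that $0$ is a regular value of both $\Pi|_B$ and $\Pi|_{\partial B}$. Put
$$W=B\cap\{\Pi=0\},\qquad b'(W)=b_*(W)-b_*(\partial W).$$

Suppose a closed $(n-1)$-manifold $Z$ contains $M$ disjoint smoothly embedded copies of $W$. The Mayer–Vietoris sequence for their union and the closure of its complement gives
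$$b_*(Z)\ge M\,b'(W).\tag{10}$$
If $\partial W=\emptyset$, the copies are unions of components, so $b_i(Z)\ge Mb_i(W)$ for each $i$.

Let $T_j$ be the Chebyshev polynomial of degree $j$, and put $\Pi_j(x)=\Pi(T_j(x_1),\dots,T_j(x_n))$.

**Lemma 9.** For each model there is $\varepsilon_\Pi>0$ with the following property. If $j\ge1$ and $f$ is a smooth real function with $\|f-\Pi_j\|_{C^1([-1,1]^n)}\le\varepsilon_\Pi$, then $\{f=0\}\cap(-1,1)^n$ contains $j^n$ disjoint copies of $W$.

*Proof.* The polynomial $T_j$ maps each of $j$ disjoint open subintervals of $(-1,1)$ diffeomorphically onto $(-1,1)$. Where $|T_j|\le1/2$,
$$|T_j'(x)|=j\sqrt{\frac{1-T_j(x)^2}{1-x^2}}\ge\frac12 .$$
Products of inverse branches therefore give $j^n$ embeddings $\iota:B\to(-1,1)^n$. They have disjoint images and satisfy $\|D\iota\|\le2$ and $\Pi_j\circ\iota=\Pi$.

Each $f\circ\iota$ is within $2\varepsilon_\Pi$ of $\Pi$ in $C^1(B)$. For small $\varepsilon_\Pi$, the isotopy lemma shows that its zero set is diffeomorphic to $W$. ∎

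We use two kinds of models.

**Model I.** For $0\le i\le n-1$, embed $S^i\times S^{n-1-i}$ in the interior of $B$ as the boundary of a tubular neighbourhood of a sphere, with these neighbourhoods disjoint. Approximate a defining function of the union in $C^1(B)$ by a polynomial. This gives a model with $\partial W=\emptyset$ and $b_i(W)\ge1$ for all $0\le i\le n-1$.

**Model II.** Itenberg and Viro [IV] constructed smooth real hypersurfaces $Y_\ell\subset\mathbb{CP}^n$ of degree $\ell$ with $b_*(\mathbb RY_\ell)=(1+o(1))\ell^n$ as $\ell\to\infty$.

Choose a generic real hyperplane at infinity, and let $Y^\infty$ be its intersection with $\mathbb RY_\ell$. By Smith–Thom, $b_*(Y^\infty)=O(\ell^{n-1})$. The part $W$ of $\mathbb RY_\ell$ in a large affine ball is the complement of a tubular neighbourhood of $Y^\infty$, and $\partial W$ is a double cover of $Y^\infty$. The Thom isomorphism and the Gysin sequence give
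$$b_*(W)\ge b_*(\mathbb RY_\ell)-b_*(Y^\infty),\qquad b_*(\partial W)\le2b_*(Y^\infty).$$
Rescaling the ball to $B$, we obtain models of degree $\ell$ with
$$b'(W)\ge(1-o(1))\ell^n.\tag{11}$$

## 5. Proof of Theorem 1(b)

Let $\Pi$ be Model I. We fix below a small constant $\theta>0$, and then a large constant $R_0$. Let $R_0\le R\le c\sqrt d$, with $c$ small.

By (G2) we can choose $K\asymp VR^{-n}$ points $p_1,\dots,p_K\in\mathbb RX$ whose coordinate balls $\{|z|\le R\}$ are disjoint. Put
$$j=\lfloor\theta R^2\rfloor,\qquad f(z)=\Pi_j\big(z/(\theta R)\big),\qquad\zeta_i=\chi(z/R)\,f\,e_{p_i}.$$
Let $U_i$ be the polydisc of radius $2\theta R$ in the chart at $p_i$.

**Step 1: a section close to $f$ on every $U_i$.** The Chebyshev recursion gives $|T_j(y)|\le(1+2|y|)^j$ for $y\in\mathbb C$. Hence
$$|f|\le C\exp\big(C\theta\log(3/\theta)R^2\big)\qquad\text{on }|z|\le R .$$
On the support of $\bar\partial\zeta_i$ we have $|e_{p_i}|^2\le e^{-cR^2}$.

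Fix $\beta>0$ so small that (H) applies to $A$ with the weight $-\beta\tilde\rho_i$, where $\tilde\rho_i$ is a smoothing of $\rho(p_i,\cdot)$. For all small $\theta$, we obtain smooth sections $u_i$ such that $\zeta_i+u_i$ is holomorphic and
$$\int_X|u_i|^2e^{\beta\rho(p_i,\cdot)}\le Ce^{-2c_2R^2},\tag{12}$$
where $c_2>0$ does not depend on $\theta$. Since $\zeta_i$ is real, we may replace $u_i$ by its real part.

Now fix $\theta$ so small that, in addition, $U_i\subset\{|z|\le R/4\}$ and $|e_{p_i}|\ge e^{-c_2R^2/2}$ on $U_i$. Put $s_*=\sum_i(\zeta_i+u_i)$.

All the $u_l$ are holomorphic on the ball $\{|z|<R/2\}$ about $p_i$. For $y\in U_i$, (12), (G3) and (G2) give
$$\sum_l|u_l(y)|\le Ce^{-c_2R^2}\sum_le^{-\beta\rho(p_l,y)/2}\le Ce^{-c_2R^2}.$$
Consequently
$$|s_*/e_{p_i}-f|\le Ce^{-c_2R^2/2}\qquad\text{on }U_i.\tag{13}$$

The $\zeta_i$ have disjoint supports, and Cauchy–Schwarz gives $|\sum u_l|^2\le C\sum|u_l|^2e^{\beta\rho(p_l,\cdot)}$. Thus $\|s_*\|^2\le Ke^{2C_3R^2}$ for a constant $C_3$. Put $\lambda=e^{-C_3R^2}$, so that $\|\lambda s_*\|^2\le K$.

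**Step 2: a small-ball estimate.** For a real section $\sigma$, expand
$$\sigma/e_{p_i}=\sum_{\alpha\in\mathbb N^n}a_{i,\alpha}(\sigma)\,(z/R)^\alpha .$$
By (G1), (G3) and Cauchy's estimates on the polydisc of radius $R$, each real linear form $a_{i,\alpha}$ has norm at most $e^{CR^2}$. Let
$$\mathcal C=\{\sigma:\ |a_{i,\alpha}(\sigma)|\le\lambda e^{-R^2}2^{|\alpha|}\text{ for all }i,\alpha\}.$$

Šidák's inequality [Si] states that $\mathbb P(|\eta_l|\le y_l\text{ for all }l)\ge\prod_l\mathbb P(|\eta_l|\le y_l)$ for centred jointly Gaussian variables $\eta_l$. It extends to countable families by monotone convergence. For a standard Gaussian $\xi$ and a constant $C_4$, it gives
$$\mathbb P(\mathcal C)\ge\prod_\alpha\mathbb P\big(|\xi|\le e^{-C_4R^2}2^{|\alpha|}\big)^K .$$

There are $O(R^{2n})$ indices with $|\alpha|\le4C_4R^2$. For each of them the probability on the right is at least $e^{-CR^2}$. For the other indices it is at least $\mathbb P(|\xi|\le2^{|\alpha|/2})$, and the product of these numbers is bounded below by a positive constant. Hence $\mathbb P(\mathcal C)\ge\exp(-CKR^{2n+2})$.

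Since $\mathcal C$ is symmetric,
$$\mathbb P(\lambda s_*+\mathcal C)\ge e^{-\|\lambda s_*\|^2/2}\,\mathbb P(\mathcal C)\ge\exp(-CVR^{n+2}).\tag{14}$$

**Step 3: conclusion.** If $\sigma\in\mathcal C$, then $|\sigma/e_{p_i}|\le2^n\lambda e^{-R^2}$ on $U_i$. By (13), every $s\in\lambda s_*+\mathcal C$ therefore satisfies
$$|s/(\lambda e_{p_i})-f|\le Ce^{-cR^2}\qquad\text{on each }U_i .$$
For $R_0$ large, Cauchy's estimates in the variable $x=z/(\theta R)$ show that Lemma 9 applies in every $U_i$. So $\mathbb RZ_s$ contains $Kj^n\ge c_3VR^n$ disjoint copies of $W$.

Given $d^{n/2}\le t\le cd^n$, take $R=\max\big(R_0,(t/(c_3V))^{1/n}\big)$. This is admissible if $c$ is small. Almost surely on the event in (14), all of $b_0,\dots,b_{n-1}$ are at least $t$. Finally, $VR^{n+2}\le Ct^{1+2/n}/d$. ∎

## 6. Proof of Theorem 1(c)

By part (b), it remains to treat $cd^n\le t\le ad^n$. It is enough to prove
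$$\mathbb P\big(b_*(\mathbb RZ_s)\ge ad^n\big)\ge e^{-Cd^{n+1}},\tag{15}$$
where $C$ may depend on $a$.

Fix $p\in\mathbb RX$. On $[1,3]^n$ we use the submultiplicative norm $\|f\|_{C^1}=\sup|f|+\sup|Df|$.

### 6.1 Many regions on which $L^m$ resembles $\mathcal O(1)$

**Lemma 10.** Let $0<a'<v(L)$. There are an integer $m\ge1$, a finite set $\Lambda$, and a family $\mathcal T$ of at least $a'm^n$ distinct $(n+1)$-element subsets of $\Lambda$, with the following property.

For every $\eta\in(0,1)$ and every neighbourhood $U$ of $p$, there are real sections $(\sigma_\alpha)_{\alpha\in\Lambda}$ of $L^m$ and smooth embeddings $\iota_\Theta:[1,3]^n\to U\cap\mathbb RX$, for $\Theta\in\mathcal T$, with disjoint images. For $\Theta=\{\alpha_0,\dots,\alpha_n\}$, the section $\sigma_{\alpha_0}$ does not vanish on the image of $\iota_\Theta$, and
$$\frac{\sigma_{\alpha_i}}{\sigma_{\alpha_0}}\circ\iota_\Theta=x_i\quad(1\le i\le n),\qquad\Big\|\frac{\sigma_\alpha}{\sigma_{\alpha_0}}\circ\iota_\Theta\Big\|_{C^1}\le\eta\quad(\alpha\notin\Theta).\tag{16}$$

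*Proof. Step 1: the Okounkov body.* Choose real algebraic local coordinates $z$ centred at $p$, and a real frame $\mathbf e$ of $L$ near $p$. Let $\Gamma_m\subset\mathbb N^n$ be the set of lexicographically smallest exponents in the Taylor series of the nonzero sections of $L^m$. We use two facts about the associated Okounkov body $\Delta\subset\mathbb R^n$.

- It is a convex body with $n!\operatorname{vol}\Delta=v(L)$ [LM, Theorem A].
- For every compact $\Delta'\subset\operatorname{int}\Delta$, we have $m\Delta'\cap\mathbb Z^n\subset\Gamma_m$ for all large $m$. This is the semigroup approximation theorem [KK, Theorem 1.6], applied to $\bigcup_m\Gamma_m\times\{m\}$. That semigroup generates the group $\mathbb Z^{n+1}$ [LM, Lemma 2.2].

*Step 2: a triangulation.* Let $\mu$ range over the linear forms $x_i$ and $x_i-x_l$ with $i<l$. The hyperplanes $\{\mu\in\mathbb Z\}$ cut $\mathbb R^n$ into lattice simplices of volume $1/n!$, whose only lattice points are their vertices. We identify each simplex with its vertex set.

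Choose a convex body $\Delta'\subset\operatorname{int}\Delta$ with $n!\operatorname{vol}\Delta'>a'$. Let $\mathcal T$ be the family of simplices contained in $m\Delta'$, and let $\Lambda$ be the set of their vertices. Fix $m$ so large that $\#\mathcal T\ge a'm^n$ and $\Lambda\subset\Gamma_m$.

Put $\nu=\sum_\mu\mu^2$. A simplex $\Theta$ is defined by inequalities $r_\mu\le\mu\le r_\mu+1$ with $r_\mu\in\mathbb Z$. The function
$$\nu_\Theta(\alpha)=\sum_\mu(\mu(\alpha)-r_\mu)(\mu(\alpha)-r_\mu-1)$$
vanishes at the vertices of $\Theta$ and is positive at all other lattice points. It has the form $\nu(\alpha)-b\cdot\alpha-b_0$, where $b\in\mathbb Z^n$ and $b_0\in\mathbb Z$ depend on $\Theta$.

*Step 3: degeneration.* For $\alpha\in\Lambda$, choose a section $f_\alpha\mathbf e^m$ of $L^m$ with
$$f_\alpha=z^\alpha+\text{lexicographically larger terms}.$$
Taking its real part, we may assume it is real.

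Let $\gamma_i=H^{n-i}$, where $H$ is an integer larger than $\max_\Lambda|\alpha|$. Then $\gamma\cdot\alpha'>\gamma\cdot\alpha$ whenever $\alpha\in\Lambda$ and $\alpha'\in\mathbb N^n$ is lexicographically larger than $\alpha$. Hence, as $\varepsilon\to0^+$,
$$\varepsilon^{-\gamma\cdot\alpha}f_\alpha(\varepsilon^{\gamma_1}y_1,\dots,\varepsilon^{\gamma_n}y_n)\longrightarrow y^\alpha$$
locally uniformly on $\mathbb C^n$.

For $\delta,\varepsilon>0$, define $\sigma_\alpha=\delta^{\nu(\alpha)}\varepsilon^{-\gamma\cdot\alpha}f_\alpha\mathbf e^m$. Given $\Theta$, substitute $z_i=\varepsilon^{\gamma_i}\delta^{-b_i}y_i$. For fixed $\delta$ and $\varepsilon\to0$,
$$\sigma_\alpha/\sigma_{\alpha_0}\longrightarrow\delta^{\nu_\Theta(\alpha)}y^{\alpha-\alpha_0}$$
with all derivatives, on compact subsets of $\mathbb R_{>0}^n$.

The map $y\mapsto(y^{\alpha_i-\alpha_0})_{1\le i\le n}$ is a diffeomorphism of $\mathbb R_{>0}^n$. For small $\varepsilon$, the map $y\mapsto(\sigma_{\alpha_i}/\sigma_{\alpha_0})_i$ therefore has an inverse branch on $[1,3]^n$, which converges in $C^1$ to the inverse of that diffeomorphism. This branch defines $\iota_\Theta$.

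Choosing first $\delta$ and then $\varepsilon$ small gives (16) and places all the images in $U$. On the image of $\iota_\Theta$, the $n+1$ largest numbers $|\sigma_\alpha|$ are exactly those indexed by $\Theta$, because $\eta<1$. So the images are disjoint. ∎

### 6.2 Proof of (15)

Fix $a<a'<v(L)$, and take $m,\Lambda,\mathcal T$ from Lemma 10. By (11) we can fix a model $\Pi$, of some degree $\ell$, with
$$a'\,b'(W)>a(\ell+n+1)^n.\tag{17}$$

Choose $r_0$ such that $L^r$ is globally generated for all $r\ge r_0$. Write
$$d=jm(\ell+n+1)+r,\qquad r_0\le r<r_0+m(\ell+n+1).$$
For each of these finitely many $r$, fix a real section $\tau_r$ of $L^r$ that does not vanish at $p$. Let $U$ be a neighbourhood of $p$ on which none of them vanishes.

Consider the homogeneous polynomial
$$\mathcal R_j(X_0,\dots,X_n)=(X_0\cdots X_n)^j\,X_0^{\ell j}\,\Pi_j\Big(\frac{X_1}{X_0}-2,\dots,\frac{X_n}{X_0}-2\Big)$$
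of degree $j(\ell+n+1)$. Each of its monomials is divisible by $X_i^j$ for every $i$. By the Chebyshev recursion, the absolute values of its coefficients sum to at most $C_5^j$, where $C_5$ depends only on $\Pi$.

Put $C_6=2^n4^{\ell+n+1}C_5$, with $C_5\geq1$. Apply Lemma 10 with $\eta=1/(2C_6)$ and the neighbourhood $U$. The resulting sections $\sigma_\alpha$ and embeddings $\iota_\Theta$ do not depend on $d$. Define
$$s_*=\tau_r\sum_{\Theta=\{\alpha_0,\dots,\alpha_n\}\in\mathcal T}\mathcal R_j(\sigma_{\alpha_0},\dots,\sigma_{\alpha_n})\ \in\ \mathbb RH^0(X,L^d).$$

Near the image of $\iota_\Theta$ we use the real frame
$$\mathbf e_\Theta=\tau_r\,(\sigma_{\alpha_0}\cdots\sigma_{\alpha_n})^j\,\sigma_{\alpha_0}^{\ell j}.$$
The term indexed by $\Theta$ contributes exactly $\Pi_j(x_1-2,\dots,x_n-2)$ to $(s_*/\mathbf e_\Theta)\circ\iota_\Theta$.

Every other simplex has a vertex $\alpha\notin\Theta$, and $\sigma_\alpha^j$ divides each monomial of the corresponding term. By (16), the ratio $\sigma_\alpha/\sigma_{\alpha_0}$ for this vertex has $C^1$ norm at most $\eta$, and all the ratios have norm at most $4$. Also $\|1/x_i\|_{C^1}\le2$. Therefore
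$$\big\|(s_*/\mathbf e_\Theta)\circ\iota_\Theta-\Pi_j(x_1-2,\dots,x_n-2)\big\|_{C^1}\le\#\mathcal T\,(C_6\eta)^j=\#\mathcal T\,2^{-j}.\tag{18}$$

Since all the sections $\sigma_\alpha$ and $\tau_r$ are fixed, $\|s_*\|\le e^{Cd}$. For the same reason, $|\mathbf e_\Theta|\ge e^{-Cd}$ on a fixed neighbourhood in $X$ of the image of $\iota_\Theta$. By (G3) and Cauchy's estimates, every $\sigma\in\mathbb RH^0(X,L^d)$ satisfies
$$\|(\sigma/\mathbf e_\Theta)\circ\iota_\Theta\|_{C^1}\le e^{Cd}\|\sigma\| .$$

Together with (18), this gives a constant $C_7$ such that, for large $d$, Lemma 9 applies in each of the $\#\mathcal T$ regions whenever $\|s-s_*\|\le e^{-C_7d}$. Almost every such $s$ has a smooth zero locus. By (10) and (17), it then satisfies
$$b_*(\mathbb RZ_s)\ge\#\mathcal T\,j^n\,b'(W)\ge a'(mj)^n\,b'(W)\ge ad^n$$
for large $d$.

The event $\{b_*(\mathbb RZ_s)\ge ad^n\}$ is a cone. After dividing by $\max(1,\|s_*\|)$, we see that it contains, up to a null set, a ball of radius $e^{-Cd}$ whose centre has norm at most $1$.

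Let $N_d=\dim\mathbb RH^0(X,L^d)=O(d^n)$. This ball contains a cube of side $e^{-Cd}/\sqrt{N_d}$, on which the Gaussian density is at least $(2\pi)^{-N_d/2}e^{-2}$. Its probability is therefore at least $e^{-CdN_d}\ge e^{-Cd^{n+1}}$. This proves (15) and completes the proof of Theorem 1. ∎
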